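\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\db}{\overline\partial}
\newcommand{\tP}{\widetilde P}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}
\title{Inverse scattering for the planar Dirac equation with an arbitrary square integrable potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lakshtanov and Vainberg reduced the Dirac inverse scattering problem with exceptional points to a Fredholm equation. They solved it near a given point for generic compactly supported potentials from a subspace of $L^p$, $p>4$. We extend the equation to all potentials in $L^2(\mathbb R^2)$, with no condition on support, size or symmetry, and show that its operator is invertible at every point. Conversely, this invertibility characterizes the scattering data of $L^2$ potentials within an explicit class of data. As an application, we reconstruct bounded complex conductivities with square integrable gradient.
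\end{abstract}

\section{Introduction}

Let $\cO\subset\mathbb R^2=\C$ be a smooth bounded domain. In impedance tomography one looks for the coefficient of the equation
\begin{equation}\label{cond}
{\rm div}(\gamma\nabla u)=0\quad\text{in }\cO,
\end{equation}
knowing its Dirichlet-to-Neumann (D-t-N) map $\Lambda_\gamma$. For alternating currents $\gamma$ is complex. Brown and Uhlmann \cite{bu} observed that $\phi=\gamma^{1/2}(\partial u,\db u)^t$ solves the Dirac equation
\begin{equation}\label{dirac}
\begin{pmatrix}\db&0\\0&\partial\end{pmatrix}\phi=Q\phi,\qquad
Q=\begin{pmatrix}0&Q_{12}\\Q_{21}&0\end{pmatrix},
\end{equation}
with $Q_{12}=-\frac12\partial\log\gamma$, $Q_{21}=-\frac12\db\log\gamma$. Our subject is the inverse scattering problem for (\ref{dirac}) with two unrelated complex entries $Q_{12},Q_{21}$.

The $\db$-method for (\ref{dirac}) was developed in \cite{bc}, \cite{sung}; for real conductivities see \cite{nach}, \cite{bu}, \cite{ap}. In the scale invariant space $L^2(\C)$ the method was justified by Brown \cite{brown} for small potentials, and by Nachman, Regev and Tataru \cite{nrt} for all potentials with $Q_{21}=\overline{Q_{12}}$. In both cases there are no {\it exceptional points}, that is, no values of the spectral parameter at which the direct problem degenerates. When such points occur, the classical data may fail to determine $Q$: they vanish for the lumps of \cite{app}.

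Building on \cite{lnv}, Lakshtanov and Vainberg \cite{lv} enclosed the exceptional points in a disk, added data on its boundary, and obtained a Fredholm equation $(I+T_z)w_z=-T_zI$. Their Theorem 2.1 assumes that $Q\in L^p_{\rm comp}$, $p>4$, and $\mathcal FQ\in L^{2-\varepsilon}$. It gives unique solvability for generic $Q$ and for $z$ near a point fixed in advance. Genericity is also required in the sequel \cite{lv2}. The later progress for complex coefficients came from Bukhgeim's quadratic phases \cite{bukh}. They give uniqueness for Lipschitz conductivities and for $Q\in L^\infty_{\rm comp}$ \cite{ltv}; for Schr\"odinger potentials in $L^p$, $p>1$, see \cite{cw}, \cite{fe}. These results concern bounded domains and do not address the equation of \cite{lv}.

We prove three statements.

1. Every $Q\in L^2(\C)$ has scattering data that consist of an $L^2$ function and a Moutard transformation of finite rank. The operator $I+T_z$ is invertible for every $Q$ and every $z$, and $Q$ is given by an explicit formula. For compactly supported $Q$ the same holds with the data of \cite{lv} (Theorem \ref{main}).

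2. Conversely, arbitrary data of this finite rank form come from a potential in $L^2(\C)$ as soon as $I+T_z$ is invertible for all $z$ (Theorem \ref{conv}). This describes the range of the scattering map on the whole of $L^2$.

3. The equation reconstructs every bounded complex conductivity with $\Re\gamma\geq c>0$ and $\gamma-1\in H^1_0(\cO)$ (section 6).

The analytic input is an inequality from \cite{nrt}, and the integration by parts in (\ref{rec}), (\ref{hdef}) also comes from that paper. We invert $I+T_z$ by means of the primitive of a product of a solution and a dual solution. In the theory of integrable systems this object is the Cauchy--Baker--Akhiezer kernel of Grinevich and Orlov \cite{go}, or the Cauchy--Jost function \cite{bpp}. The algebra of Moutard transformations is well known (see \cite{tai}), and Grinevich and Novikov \cite{gn} used them to remove contour poles from $\db$-equations. Lemma \ref{dress} is a form of the dressing method \cite{zm}.

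\section{Main results}

For $\zeta\in\C$ let $[\zeta]={\rm diag}(\zeta,\overline\zeta)$, and let
\[
[d\zeta]={\rm diag}(d\zeta,d\overline\zeta),\quad
\sigma={\rm diag}(1,-1),\quad
E=E(z,k)={\rm diag}(e^{kz},e^{\overline{kz}}).
\]
Thus $E$ is $e^{\Re kz}$ times a unitary matrix. The diagonal and off-diagonal parts of a matrix $M$ are $M^d$ and $M^o$. An integral with no indicated domain or measure is an area integral over $\C$.

The operator $\cD$ applies $\db$ to the first row of a matrix and $\partial$ to the second row. The operator $\cD'$ does the same to the columns. Their inverses are
\[
\cC F=\pi^{-1}[\,\cdot\,]^{-1}*F,\quad \cC'F=\pi^{-1}F*[\,\cdot\,]^{-1},
\qquad\text{and}\quad \int F\,\cC G=-\int(\cC'F)\,G .
\]
If $F$ is only in $L^2$, then $\cC(F)$ denotes the solution $u\in L^4$ of $\cD u=F$, when there is one. It is unique by the Liouville theorem. We use $\cC'(F)$ in the same way.

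Let $Q\in L^2(\C)$ be off-diagonal and $Q_k=E^{-1}QE$. A point $k$ is {\it exceptional} if the operator $I-\cC Q_k$ has a kernel in $L^4(\C)$. These points form a compact set $\cE$. For almost all other $k$, equation (\ref{dirac}) has a unique {\it scattering solution}
\[
\Phi(z,k)=E\,m(z,k),\qquad m(\cdot,k)-I\in L^4(\C).
\]
The classical scattering transform is $h(k)=\pi^{-1}(\int Q_km)^o$, understood as in (\ref{hdef}). It is square integrable outside any disk $D=\{|k|<A\}$ that contains $\cE$. These facts are proved in section 3.

By {\it data} on $D$ we mean an off-diagonal matrix $S\in L^2(\C)$ and a $2\times2$ kernel $H(\eta,\zeta)\in L^2_\zeta(\partial D;L^8_\eta(D))$, together with a base point $k_0\in\overline D$. The data define an equation for rows $W(k)\in L^4_{\rm loc}(\C)$:
\begin{equation}\label{rh}
\cD'W=\cN W:=WS+\tfrac12(JW)[\nu]\,\delta_{\partial D}.
\end{equation}
Here $\nu=k/A$, $\delta_{\partial D}$ is the arc length measure $dl$ on $\partial D$, and
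\begin{gather*}
JW(\zeta)=\int_DW(\eta)[\kappa_\zeta(\eta)-\kappa_{k_0}(\eta)]H(\eta,\zeta)\,d^2\eta,\\
\kappa_p(\eta)=\frac1{2\pi}\Big(\frac1{\overline p-\overline\eta}+\frac p{A^2-p\overline\eta}\Big).
\end{gather*}
So (\ref{rh}) is a $\db$-equation off $\partial D$, and the exterior limit of $W$ on $\partial D$ exceeds the interior one by $JW$. The field $\kappa_p$ is the gradient of the Neumann function of $D$, and $|\kappa_p(\eta)|\leq(\pi|p-\eta|)^{-1}$. By the Green formula,
\begin{equation}\label{volt}
JW(\zeta)=\int_{k_0}^\zeta W(\eta)[d\eta]H(\eta,\zeta)
\end{equation}
whenever the form under the integral is closed. The right-hand side means the increment of its primitive, which lies in $W^{1,8/3}(D)\subset C(\overline D)$.

Let $\cW$ be the space of restrictions to $\C\setminus D$ of the solutions of (\ref{rh}). Data with the same $\cW$ are called {\it equivalent}. We call $(S,H)$ {\it scattering data of} $Q$ if $\cE\subset D$ and the rows of $\Phi(z,\cdot)$ belong to $\cW$ for a.e.\ $z$. This forces $S=h$ outside $D$. Two kinds of data will appear.

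{\it The data of} \cite{lv} are defined for compactly supported $Q$ and $k_0\notin\cE$ by
\begin{equation}\label{lvdata}
H(\eta,k)=\frac1\pi\int E(\cdot,\eta)^{-1}Q\,\Phi(\cdot,k),\qquad
S(k)=\begin{cases}H(k,k)^o,&k\notin D,\\0,&k\in D.\end{cases}
\end{equation}

{\it Data of finite rank} are defined without reference to a potential. Take any off-diagonal $S\in L^2(\C)$, an integer $N\geq0$, and matrices $P,\tP,\omega$ of sizes $N\times2$, $2\times N$, $N\times N$. Assume that $P,\tP\in W^{1,p}(D)$ for all $p<2$ and that
\begin{equation}\label{fr}
\cD'P=PS,\quad\cD\tP=S\tP,\quad d\omega=P[dk]\tP\ \text{ in }D,\qquad
\det\omega\neq0\ \text{ on }\partial D.
\end{equation}
The first two equations make the form $P[dk]\tP$ closed, and $\omega\in W^{1,s}(D)$ for all $s<\infty$. Put $k_0=A$ and
\[
H(\eta,\zeta)=-\tP(\eta)\,\omega(\zeta)^{-1}P(\zeta).
\]

For any data and any $z\in\C$ let $S_z=ESE^{-1}$, and define
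\[
T_zw=-\cC'\big(\cN(wE)E^{-1}\big),\qquad w\in L^4(\C_k).
\]
This operator is compact and continuous in $z$, and $T_zI\in L^4$ for a.e.\ $z$ (Lemma \ref{comp}). Let $Z$ be the closed set of those $z$ for which $I+T_z$ is not invertible. For a.e.\ $z\notin Z$ let $w_z\in L^4$ solve
\begin{equation}\label{inteq}
(I+T_z)w_z=-T_zI,
\end{equation}
and put $v_z=I+w_z$, $j_z=J(v_zE)E^{-1}$. The reconstruction formula is
\begin{equation}\label{rec}
\pi Q(z)=\int S_z-\int w_z^oS_z\,\cC(S_z)
+\frac12\int_{\partial D}\Big(j_z[\nu]\big(I-\cC(S_z)\big)\Big)^o\,dl .
\end{equation}
All operations in (\ref{rec}) act in $k$, and the first term is an $L^2$ Fourier transform.

\begin{theorem}\label{main}
Let $Q\in L^2(\C)$, and let $D\supset\cE$. Then the following holds.
\begin{itemize}
\item $Q$ has scattering data of finite rank with $\cE=\{\det\omega=0\}$. If $Q$ has compact support, then (\ref{lvdata}) are scattering data of $Q$ as well.
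\item For any scattering data of $Q$, the operator $I+T_z$ is invertible in $L^4(\C)$ for every $z\in\C$.
\item For a.e.\ $z$ we have $\Phi(z,\cdot)=v_zE$ outside $D$, and $Q(z)$ is given by (\ref{rec}).
\item All scattering data of $Q$ on $D$ are equivalent. Namely, $\cW$ is the closure in $L^4_{\rm loc}(\C\setminus D)$ of the rows $\int\varphi(z)\Phi(z,\cdot)d^2z$, where the row $\varphi$ is bounded and compactly supported.
\end{itemize}
\end{theorem}

\begin{theorem}\label{conv}
For arbitrary data of finite rank the set $Z$ is compact, and the function (\ref{rec}) is square integrable outside each neighborhood of $Z$. The data are scattering data of a potential in $L^2(\C)$ if and only if $Z=\emptyset$.

Consequently, the potentials $Q\in L^2(\C)$ with $\cE\subset D$ are in one-to-one correspondence with the equivalence classes of data of finite rank on $D$ for which $Z=\emptyset$.
\end{theorem}

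\noindent{\bf Remarks.} 1) The spectral parameter $\varkappa$ of \cite{lv} is related to ours by $k=i\overline\varkappa/2$, and the unknown there is $w_z$ with its first column conjugated. The jump is written there as an integral over $\partial D$ with a logarithmic kernel. By the Cauchy formula it equals (\ref{volt}) when $W\in C(\overline D)$ and $\cD'W=0$ in $D$. (A factor $2\pi i$ is missing from the area term in the preprint of \cite{lv}; we restore it.) Hence a null vector in $L^s\cap C(\overline D)$, $s>2$, of the operator of \cite{lv} is a null vector of $I+T_z$. It lies in $L^4$ by Lemmas \ref{est} and \ref{comp}, so it vanishes. Thus the equation of \cite[Theorem 2.1]{lv} is uniquely solvable for all potentials considered there and all $z$.

2) The exponent $2$ cannot be lowered. Mandache \cite{man} constructed $0\neq u\in C_0^\infty(\C)$ with $\db u=Vu$, where $V\in L^p$ for all $p<2$. Take $Q_{12}=\overline{Q_{21}}=Vu/\overline u$ where $u\neq0$, and $Q=0$ elsewhere. Then $(u,\overline u)^t$ is a compactly supported solution of (\ref{dirac}), so every $k$ is exceptional.

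3) The condition $Z=\emptyset$ is not automatic. If $N=0$ and $S_{21}=-S_{12}=(1+|k|^2)^{-1}$, then $(\overline k,1)/(1+|k|^2)$ is a null vector of $I+T_0$.

4) Let $B$ be a bounded set. By Theorem \ref{main} and Lemma \ref{dress}, $I+T_z$ stays invertible for all $z\in B$ under any sufficiently small error in $(S,H)$, and (\ref{rec}) is Lipschitz in the data with values in $L^2(B)$. In particular, cutting off $S$ at a large radius $\rho$ changes $Q$ in $L^2(B)$ by at most $C\|S\|_{L^2(|k|>\rho)}$.

\section{Derivation of the equation in the spectral variable}

\begin{lemma}\label{est}
Let $Q\in L^2(\C)$ and $2<s,t<\infty$.

1) The operator $\cC Q_k$ is compact in $L^s$, is continuous in $k$, and has norm at most $C_s\|Q\|_2$. For large $|k|$ the inverse $(I-\cC Q_k)^{-1}$ exists and is uniformly bounded.

2) The function $\cC(Q_k)$ exists for a.e.\ $k$, and $\|\cC(Q_k)\|_{L^s(\C_z\times\C_k)}\leq C_s\|Q\|_2$ if $s\geq4$.

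3) Let an operator $T$ be compact in $L^s$ and in $L^t$. If $u\in L^s$ and $(I+T)u\in L^s\cap L^t$, then $u\in L^t$.

Statements 1) and 2) also hold for $\cC'$ with multiplication from the right, and for $S_z$ with the roles of $z$ and $k$ exchanged.
\end{lemma}
\pf 1) For $q\in L^2$ the operator $\db^{-1}q$ is compact in $L^s$ and has norm at most $C_s\|q\|_2$ \cite[Lemma 4.2]{nach}. Continuity follows, since $k\mapsto Q_k$ is continuous in $L^2$. Let $e_k$ be multiplication by $e^{kz-\overline{kz}}$. The operator $(\cC Q_k)^2$ is diagonal, and its first entry is $(\db^{-1}Q_{12})e_{-k}(\partial^{-1}Q_{21})e_k$. As $k\to\infty$, the factor $e_{-k}$ tends to zero weakly, and it stands between two compact operators. The second entry is similar. So $\|(\cC Q_k)^2\|\to0$, which gives the inverse.

2) By \cite[Corollary 2.2]{nrt},
\[
\|\db^{-1}(e_kq)\|_4^4\leq C\|q\|_2^2\,\big(M\widehat q(\xi_k)\big)^2,
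\]
where $M$ is the Hardy--Littlewood maximal operator and $\xi_k$ is the frequency of $e_{-k}$. Integration in $k$ gives the case $s=4$. For $s>4$ use the Gagliardo--Nirenberg inequality $\|u\|_s^s\leq C\|u\|_4^4\|\nabla u\|_2^{s-4}$ and the bound $\|\nabla u\|_2\leq C\|\db u\|_2$.

3) The operator $I+T$ has index zero in $L^s$ and in its dense subspace $L^s\cap L^t$. On passing to this subspace the kernel can only shrink, and the space of functionals that annihilate the range can only grow. So neither changes. Hence $(I+T)u=(I+T)u'$ with $u'\in L^s\cap L^t$, and $u-u'\in L^s\cap L^t$.

The last assertion follows by transposition. \qed

\medskip
We need the direct problem for slightly more general potentials. Let $a,b$ be bounded compactly supported matrix functions of sizes $2\times N$ and $N\times2$. For columns $\phi$ and rows $\psi$ put
\[
V\phi=Q\phi-a\int b\phi,\qquad \psi V=\psi Q-\Big(\int\psi a\Big)b,\qquad V_k=E^{-1}VE .
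\]

\begin{lemma}\label{direct}
Let $\Gamma$ be a closed disk or, if $V=Q$, the complement of an open disk. Suppose that $I-\cC V_k$ is invertible in $L^4$ for $k\in\Gamma$. Then the equations
\[
m=I+\cC(V_km),\qquad n=I-\cC'(nV_k)
\]
have unique solutions with $m-I,\ n-I\in L^s(\C\times\Gamma)$ for all $4\leq s<\infty$. Let $\Phi=Em$, $\Psi=nE^{-1}$, $R_k=E(I-\cC V_k)^{-1}\cC E^{-1}$, and
\begin{equation}\label{hdef}
\pi h(k)=\int Q_k-\int\cC'(Q_k)\,(V_km)^d-\Big(\int E^{-1}a\int b\Phi\Big)^o .
\end{equation}
Then $h\in L^2(\Gamma)$, and in the interior of $\Gamma$
\begin{equation}\label{dbar}
\cD'_k\Phi=\Phi h,\qquad \cD_k\Psi=h\Psi,\qquad d_k(R_ka)=\frac1\pi\,\Phi\,[dk]\int\Psi a .
\end{equation}
\end{lemma}
\pf The transpose of $I-\cC V_k$ is the operator $g\mapsto g+(\cC'g)V_k$ in $L^{4/3}$. It is invertible exactly when $n\mapsto n+\cC'(nV_k)$ is invertible in $L^4$. By Lemma \ref{est}, both inverses exist in each $L^s$ and are bounded uniformly on $\Gamma$, and the claim about $m,n$ follows. Since $(Q_km)^d=Q_km^o$, we have $(V_km)^d\in L^4_k(\Gamma;L^{4/3}_z)$. The Plancherel theorem and Lemma \ref{est} now give $h\in L^2(\Gamma)$.

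Replace $Q$ by $Q1_{|z|<\rho}$, keeping $a,b$, and let $\rho\to\infty$. The same estimates show that $m-I$ and $n-I$ converge in $L^4(\C\times\Gamma)$, that $h$ converges in $L^2(\Gamma)$, and that $R_ka$ converges in $L^4_{\rm loc}$. So it is enough to prove (\ref{dbar}) for compactly supported $Q$.

In that case $(m-I)^d=\cC((V_km)^d)$ shows that
\[
\pi h=\Big(\int E^{-1}V\Phi\Big)^o=\Big(\int\Psi VE\Big)^o .
\]
The operator $G_k=E\cC E^{-1}$ has kernel $\pi^{-1}E(z-z',k)[z-z']^{-1}$. Therefore
\begin{equation}\label{dG}
d_kG_k\ \text{ has kernel }\ \pi^{-1}E(z,k)[dk]E(z',k)^{-1}.
\end{equation}
In $L^4$ of any large disk we have $\Phi=(I-G_kV)^{-1}E$, $\Psi=E^{-1}(I-VG_k)^{-1}$ and $R_k=(I-G_kV)^{-1}G_k$. All three are smooth in $k$. By (\ref{dG}),
\begin{equation}\label{dPhi}
d_k\Phi=\big((I-G_kV)^{-1}(E[z])\big)[dk]+\frac1\pi\Phi[dk]\int E^{-1}V\Phi .
\end{equation}
The first term has no $d\overline k$ in its first column and no $dk$ in its second column. This gives $\cD'_k\Phi=\Phi h$, and the transposed computation gives $\cD_k\Psi=h\Psi$. The last identity follows from $dR_k=(I-G_kV)^{-1}dG_k\,(I-VG_k)^{-1}$. \qed

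\medskip
Next we rewrite (\ref{rh}) for data of finite rank. Fix $0<A_1<A$ such that $\det\omega\neq0$ in the ring $K=\{A_1\leq|k|\leq A\}$. Put
\[
\widehat S=S-(\tP\omega^{-1}P)^o\ \text{ in }K,\qquad \widehat S=S\ \text{ outside }D .
\]
We call $(W,W^0,\Omega)$ a {\it triple} if $W^0\in L^4(D)$, $W\in L^4_{\rm loc}(|k|\geq A_1)$, and
\begin{gather*}
\cD'W^0=W^0S,\quad d\Omega=W^0[dk]\tP\ \text{ in }D,\\
W=W^0-\Omega\omega^{-1}P\ \text{ in }K,\qquad \cD'W=W\widehat S\ \text{ for }|k|>A_1 .
\end{gather*}
Here $\Omega\in W^{1,3}(D)\subset C(\overline D)$. For each constant row $c$ there is a {\it trivial} triple $(0,cP,c\omega)$. By adding one we can make $\Omega$ vanish at any chosen point of $K$.

\begin{lemma}\label{triple}
1) The solutions of (\ref{rh}) are exactly the functions equal to $W^0$ in $D$ and to $W$ outside $D$, where $(W,W^0,\Omega)$ is a triple with $\Omega(k_0)=0$.

2) Let $A_1<A_2<A$. Restrict $P,\tP,\omega$ to $|k|<A_2$, and replace $S$ by $\widehat S$ for $|k|>A_2$. Each triple for these new data extends to a triple for the original data.
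\end{lemma}
\pf 1) Let $W^0,\Omega$ satisfy the two equations in $D$. In $K$ put $u=\Omega\omega^{-1}$ and $W=W^0-uP$. Then
\begin{equation}\label{du}
du=W[dk]\tP\omega^{-1},\qquad \cD'(uP)=uPS+W(\tP\omega^{-1}P)^o .
\end{equation}
So $\cD'W=W\widehat S$ inside $K$. If $\Omega(k_0)=0$, then $JW^0=-uP$ on $\partial D$ by (\ref{volt}). For $|k|>A_1$ the glued function equals $W+1_DuP$. Since $uP\in W^{1,p}(K)$ for $p<2$, we have
\[
\cD'(1_DuP)=1_D\cD'(uP)-\tfrac12uP[\nu]\delta_{\partial D}.
\]
Hence (\ref{rh}) holds if and only if $\cD'W=W\widehat S$ in the whole region $|k|>A_1$.

2) From (\ref{fr}) we get $\cD(\tP\omega^{-1})=\widehat S\tP\omega^{-1}$. So the form $W[dk]\tP\omega^{-1}$ is closed in $K$. It is exact for $A_1<|k|<A_2$, hence its primitive $u$ extends to $K$. Put $W^0=W+uP$ and $\Omega=u\omega$ there, and use (\ref{du}). \qed

\begin{lemma}\label{exist}
The first statement of Theorem \ref{main} is true.
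\end{lemma}
\pf Choose a bounded off-diagonal $Q^1$, supported in a square $B$, with $\|Q-Q^1\|_2$ small. Let $\Pi$ be averaging over the cells of a fine grid in $B$. Then $V=Q-Q^1\Pi$ has the form considered in Lemma \ref{direct}, and
\[
\cC V_k=\cC(Q-Q^1)_k+\cC E^{-1}Q^1(I-\Pi)E .
\]
The operators $\cC E^{-1}Q^1:L^4(B)\to L^4(\C)$ are compact and continuous in $k$. As the grid is refined, $\Pi^*\to I$ strongly. So the last term tends to zero in norm, uniformly on $\Gamma=\{|k|\leq2A\}$, and we can arrange that $\|\cC V_k\|<1$ on $\Gamma$.

Let $\Phi^0,\Psi^0,h^0,R_k$ be given by Lemma \ref{direct} for this $V$. Put $S=h^0$ in $D$, $S=h$ outside $D$, and
\[
P=\int b\Phi^0,\quad \tP=-\frac1\pi\int\Psi^0a,\quad \omega=I-\int bR_ka,\quad \Omega=-R_ka .
\]
By (\ref{dbar}), the differential equations in (\ref{fr}) hold, and $d_k\Omega=\Phi^0[dk]\tP$. The matrices $P,\tP$ lie in every $L^s(\Gamma)$, $s<\infty$, so by interior regularity they lie in $W^{1,p}(D)$ for $p<2$. Further,
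\[
(I-\cC V_k)^{-1}(I-\cC Q_k)u=u-E^{-1}R_ka\int bEu .
\]
Hence $k\in\Gamma$ is exceptional if and only if $\det\omega(k)=0$. For the other $k$ we get $\Phi=\Phi^0+R_ka\int b\Phi$ and $\int b\Phi=\omega^{-1}P$, that is, $\Phi=\Phi^0-\Omega\omega^{-1}P$. Take $A_1$ so close to $A$ that $\cE\subset\{|k|<A_1\}$. Lemma \ref{direct} for $Q$ gives $\cD'_k\Phi=\Phi h$ for $|k|>A_1$, and $\Phi h=\Phi\widehat S$ in $K$ by (\ref{du}). So for a.e.\ $z$ the rows of $(\Phi,\Phi^0,\Omega)$ are triples. After adding trivial triples we can apply Lemma \ref{triple}.

For compactly supported $Q$ we follow \cite{lv}. Let $\Phi^+=(I-G_{k_0}Q)^{-1}E$, so that $\cD'_k\Phi^+=0$. Integration of (\ref{dG}) gives
\[
(I-G_{k_0}Q)\Phi(\cdot,k)=E(\cdot,k)+\int_{k_0}^kE(\cdot,\eta)[d\eta]H(\eta,k).
\]
Applying $(I-G_{k_0}Q)^{-1}$, we find $\Phi=\Phi^++J\Phi^+$ on $\partial D$. So the matrix equal to $\Phi^+$ in $D$ and to $\Phi$ outside $D$ solves (\ref{rh}). \qed

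\section{Analysis of the operator $T_z$}

In this section the data need not come from a potential. For $\rho>A$ let $K_\rho=\{A<|k|<\rho\}$. Let $\cW_\rho$ be the space of restrictions to $K_\rho$ of the $L^4$ solutions of (\ref{rh}) in the disk $|k|<\rho$.

\begin{lemma}\label{comp}
The operator $T_z$ is compact in $L^4$, and in each $L^s$, $2<s<\infty$, if $H$ is bounded. It is norm continuous in $z$. For bounded $B$, both $\sup_{z\in B}\|T_z\|$ and $\|T_zI\|_{L^4(B\times\C)}$ are at most $C_B(\|S\|_2+\|H\|)$. The space $\cW_\rho$ is closed in $L^4(K_\rho)$.
\end{lemma}
\pf The term with $S$ is covered by Lemma \ref{est}. By the trace theorem, $\cC$ maps $L^{s'}(\C)$ into $L^{s/(s-2)}(\partial D)$. By duality, $j\mapsto\cC'(j\delta_{\partial D})$ is bounded from $L^{s/2}(\partial D)$ to $L^s(\C)$.

The functions $\kappa_p$ are bounded in $L^r(D)$ for $r<2$. So the kernel of $J$ lies in $L^{s/2}_\zeta(L^{s'}_\eta)$ for $s=4$, and for all $s>2$ if $H$ is bounded. This norm dominates the operator norm from $L^s(D)$ to $L^{s/2}(\partial D)$, and degenerate kernels are dense for it. Hence $J$ is compact. Continuity and the bounds follow from the same estimates.

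Let $\chi\in C_0^\infty(|k|<\rho)$ be real and equal to one near $\overline D$. A solution of (\ref{rh}) satisfies $(I+T_0)(\chi W)=\cC'(W[\db\chi])$, so
\[
\|W\|_{L^4(|k|<\rho)}\leq C\|W\|_{L^4(K_\rho)}+\|T_0(\chi W)\|_4 .
\]
The solutions form a closed subspace and $T_0$ is compact. Therefore the restriction map has closed range. \qed

\medskip
By the Liouville theorem, for $w\in L^4$ and $f\in L^{4/3}$,
\begin{equation}\label{equiv}
(I+T_z)w=\cC'f\iff \cD'(wE)=\cN(wE)+fE .
\end{equation}
In the same way, (\ref{inteq}) means that $v_zE$ solves (\ref{rh}).

\begin{lemma}\label{dress}
Let $B$ be compact and disjoint from $Z$. Then (\ref{rec}) defines $Q\in L^2(B)$. The map $(S,H)\mapsto Q\in L^2(B)$ is defined and Lipschitz near the given data. Outside $Z$ we have $\cD_z(v_zE)=Q\,v_zE$, and in $L^2(B)$
\begin{equation}\label{flux}
\pi Q(z)=\lim_{\rho\to\infty}\int_{|k|<\rho}(\cD'_kv_z)^o .
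\end{equation}
\end{lemma}
\pf By Lemma \ref{comp}, $(I+T_z)^{-1}$ is uniformly bounded for $z\in B$ and for all nearby data, and $w\in L^4(B\times\C)$ is a Lipschitz function of the data. The second term of (\ref{rec}) is at most $\|w_z\|_4\|S\|_2\|\cC(S_z)\|_4$. For the third term we have
\[
\|j_z\|_{L^2(\partial D)}\leq C\|H\|(1+\|w_z\|_4),\quad
\|\cC(S_z)\|_{L^2(\partial D)}\leq C(\|\cC(S_z)\|_4+\|S\|_2).
\]
By Lemma \ref{est}, (\ref{rec}) is thus a sum of bounded multilinear expressions in $w,S,H$ with values in $L^2(B)$. This proves the first two claims.

The measure $\mu=\cD'_kv_z$ equals $v_zS_z+\frac12j_z[\nu]\delta_{\partial D}$, and $w_z^d=\cC'\mu^d$. With $S^\rho=S1_{|k|<\rho}$ we get
\begin{equation}\label{parts}
\int_{|k|<\rho}(v_zS_z)^o=\int S^\rho_z+\int w_z^dS_z^\rho=\int S_z^\rho-\int\mu^d\,\cC(S_z^\rho).
\end{equation}
Letting $\rho\to\infty$ gives (\ref{flux}).

If $S$ has compact support, then $W=v_zE$ solves
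\[
W(k)=E(z,k)+\frac1\pi\int(\cN W)(\zeta)\,E(z,k-\zeta)[k-\zeta]^{-1},
\]
where $\cN$ does not depend on $z$. Differentiate in $z$ as in (\ref{dG}), (\ref{dPhi}). This gives $\cD_zW=QW$ with $\pi Q=\int\mu^o$. For general $S$, apply this to $S^\rho$ and use the Lipschitz dependence on the data. \qed

\medskip
The operator $T_z$ contains exponentials that grow with $|z|$. For data of finite rank they can be removed by moving the base point.

\begin{lemma}\label{large}
For data of finite rank there is $R$ such that $Z\subset\{|z|\leq R\}$. Moreover, $w_z(k)\in L^4(|z|>R,\,|k|>A)$, and the function (\ref{rec}) is in $L^2(|z|>R)$.
\end{lemma}
\pf Let $c=0$ or $c=I$, and let $vE$ be a matrix solution of (\ref{rh}) with $v-c\in L^4$. Take the corresponding triple and add a trivial one so that
\[
\Omega(k_*)=0,\qquad k_*=-A\overline z/|z| .
\]
Fix $A_2\in(A_1,A)$ and a smooth real $\chi$ that vanishes near $\{|k|\leq A_1\}$ and equals one for $|k|\geq A_2$. Put
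\[
v^0=W^0E^{-1},\quad v^\chi=\big(\chi W+(1-\chi)W^0\big)E^{-1},\quad S^\chi=\chi\widehat S+(1-\chi)S .
\]
Then $v^\chi=v$ outside $D$. From $W-W^0=-\Omega\omega^{-1}P$ we get, in the whole plane,
\begin{equation}\label{glued}
\cD'v^\chi=v^\chi S^\chi_z+\Omega FE^{-1},\quad
F=-\omega^{-1}P\big([\db\chi]+\chi(1-\chi)(\widehat S-S)\big).
\end{equation}
The matrix $F$ does not depend on $z$, is supported in $|k|\leq A_2$, and lies in $W^{1,p}$ for all $p<2$.

Let $\Delta$ be the convex hull of $k_*$ and the disk $|k|\leq A_2$. These sets are congruent for all $z$, and in $\Delta$
\[
\Re\,(k-k_*)z\geq\epsilon|z||k-k_*|,\qquad \epsilon=(A-A_2)/(2A).
\]
Put $f=\Omega e^{-\Re kz}$ and $g=|\nabla\Omega|e^{-\Re kz}$. Norms of $f,g,v^0$ will be taken over $\Delta$. We have $\|g\|_3\leq C\|v^0\|_4\|\tP\|_{12}$. Integration along the segment from $k_*$ gives
\[
|f(k)|\leq\int_0^1|k-k_*|\,e^{-\epsilon(1-t)|z||k-k_*|}\,g(k_*+t(k-k_*))\,dt .
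\]
The factor in front of $g$ is at most $C((1-t)|z|)^{-14/15}$. The dilated function $g$ has $L^3$ norm at most $t^{-2/3}\|g\|_3$. So for $|z|\geq1$
\[
\|f\|_3\leq C|z|^{-14/15}\|g\|_3,\qquad
\|\nabla f\|_3\leq\|g\|_3+|z|\|f\|_3\leq C|z|^{1/15}\|g\|_3 .
\]
The inequality $\|f\|_5\leq C\|f\|_3^{11/15}\|f\|_{W^{1,3}}^{4/15}$ now gives
\begin{equation}\label{small}
\|f\|_5\leq C|z|^{-2/3}\|v^0\|_4 .
\end{equation}

Since $P\in L^{20}$, we have $\|v^0-v^\chi\|_{L^4(\Delta)}\leq C\|f\|_5$. Also $\|\Omega FE^{-1}\|_{4/3}\leq C\|f\|_5$. For large $|z|$, Lemma \ref{est} applied to (\ref{glued}) gives
\[
\|v^\chi-c\|_4\leq C\big(\|\cC'(cS_z^\chi)\|_4+\|f\|_5\big).
\]
Combining these bounds with (\ref{small}), we obtain for $|z|>R$
\begin{equation}\label{apr}
\|v^\chi-c\|_4+\|v^0-c\|_4+\|f\|_5\leq C\big(\|\cC'(cS^\chi_z)\|_4+|c||z|^{-2/3}\big)=:\lambda(z).
\end{equation}

Let $c=0$. Then $W^0$ and $\Omega$ vanish in $\Delta$, and $W=0$ for $|k|>A_2$. By (\ref{du}) the whole triple vanishes. So the original triple was trivial, and it is zero because $\Omega(k_0)=0$. Hence $z\notin Z$.

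Let $c=I$. Then $\lambda\in L^4(|z|>R)$ by Lemma \ref{est}, which proves the claim about $w$. Since $v-v^\chi$ is supported in $\overline D$, we may replace $v$ by $v^\chi$ in (\ref{flux}). Using (\ref{glued}) and arguing as in (\ref{parts}), we get
\[
\pi Q(z)=\int S^\chi_z-\int(\cD'v^\chi)^d\,\cC(S_z^\chi)+\int(\Omega FE^{-1})^o .
\]
The first term is in $L^2$. The second is at most $C\lambda(z)\|\cC(S_z^\chi)\|_4$, a product of two $L^4$ functions. In the third we integrate by parts. Its $(1,2)$ entry is
\[
\int\Omega_{1\cdot}F_{\cdot2}\,e^{-\overline{kz}}
=\frac1{\overline z}\int\Big(v^0_{12}\,\tP_{2\cdot}F_{\cdot2}+e^{-\overline{kz}}\,\Omega_{1\cdot}\db F_{\cdot2}\Big),
\]
which is at most $C\lambda(z)/|z|$ by (\ref{apr}). The $(2,1)$ entry is treated in the same way with $\partial$. Since $\lambda/|z|\in L^2(|z|>R)$, the proof is complete. \qed

\medskip
The next lemma turns solutions of the dual equation in $z$ into solutions of the equation in $k$. It will be used in both theorems.

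\begin{lemma}\label{prim}
Let $Q\in L^2$. Let $\Phi=Em$ be defined for $|k|>A$, with $m-I\in L^4(\C\times\{|k|>A\})$ and $\cD_z\Phi=Q\Phi$, and let the rows of $\Phi(z,\cdot)$ lie in $\cW$ for a.e.\ $z$. Let $|\zeta|>A$, and let a row $\psi=nE(\cdot,\zeta)^{-1}$ satisfy
\[
\cD'_z\psi=-\psi Q,\qquad n-c\in L^8(\C),
\]
with a constant row $c$. Then for a.e.\ $k$ the form $\psi\sigma[dz]\Phi(\cdot,k)$ has a continuous primitive $Y(\cdot,k)$ with the following properties for every $z$.

1) Put $r=|k-\zeta|$, $p_r(z)=e^{-r|z|/2}/|z|$ and $Y_0=c\sigma E(z,k-\zeta)[k-\zeta]^{-1}$. Then
\begin{equation}\label{Yest}
|Y-Y_0|\,e^{-\Re(k-\zeta)z}\leq C\,p_r*\big(|n-c|+|c||m-I|+|n-c||m-I|\big).
\end{equation}
With $\alpha=\|n-c\|_8$ and $\beta(k)=\|m(\cdot,k)-I\|_4$, the right-hand side is at most
\begin{equation}\label{Yest2}
C\big(\alpha r^{-3/4}+|c|\beta r^{-1/2}+\alpha\beta r^{-1/4}\big).
\end{equation}

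2) If $A<\rho<|\zeta|$, then $Y(z,\cdot)$ lies in the closure $\mathcal L_\rho$ in $L^4(K_\rho)$ of the rows $\int\varphi(z')\Phi(z',\cdot)d^2z'$, $\varphi\in L^\infty_{\rm comp}$. Moreover, $\mathcal L_\rho\subset\cW_\rho$.

3) If $Y(z,\cdot)S$ is integrable near $\zeta$, then $\cD'_kY=YS+\pi c\sigma\delta_\zeta$ for $|k|>A$.
\end{lemma}
\pf The two Dirac equations give $\db(\psi_1\Phi_{1\cdot})+\partial(\psi_2\Phi_{2\cdot})=0$. The product rule applies because both factors are locally in $L^4\cap W^{1,4/3}$. So the form is closed. Let $\Theta$ be a closed arc of the unit circle on which $\Re(k-\zeta)\theta<0$, and put
\begin{equation}\label{cone}
Y(z,k)=-\frac1{|\Theta|}\int_\Theta\int_0^\infty\psi(z+t\theta)\,\sigma[\theta]\,\Phi(z+t\theta,k)\,dt\,|d\theta| .
\end{equation}
In other words, if $y_1,y_2$ are the Cartesian components of the form, then $Y=\sum_iX_i*y_i$. Here $X(x)=x/(|\Theta||x|^2)$ when $-x/|x|\in\Theta$, and $X=0$ otherwise.

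After division by $e^{\Re(k-\zeta)z}$, the $y_i$ lie in $L^\infty+L^8+L^4+L^{8/3}$, and $X$ decays exponentially. So the integral converges, and $Ye^{-\Re(k-\zeta)z}$ is bounded and continuous. Since $\partial_jy_i=\partial_iy_j$ and ${\rm div}X=\delta_0$, we have $\partial_jY=y_j$. Only one primitive can be $O(e^{\Re(k-\zeta)z})$, so $Y$ does not depend on $\Theta$.

1) Take for $\Theta$ the arc where $\Re(k-\zeta)\theta\leq-r/2$. If $n,m$ are replaced by $c,I$, then (\ref{cone}) becomes $Y_0$. This proves (\ref{Yest}). The bound (\ref{Yest2}) follows from the H\"older inequality and $\|p_r\|_q=C_qr^{1-2/q}$ with $q=8/7,\ 4/3,\ 8/5$.

2) A small arc around $\overline\zeta/|\zeta|$ serves for all $k\in K_\rho$ at once. Then (\ref{cone}) converges as an integral with values in $L^4(K_\rho)$, because for each $\epsilon>0$
\[
\int\frac{e^{-\epsilon|z'-z|}}{|z'-z|}\,|n(z')|\,\big(1+\|m(z',\cdot)-I\|_4\big)\,d^2z'<\infty .
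\]
So $Y(z,\cdot)\in\mathcal L_\rho$. The inclusion $\mathcal L_\rho\subset\cW_\rho$ holds since $\cW_\rho$ is closed.

3) One arc also serves for all $k$ near a given point other than $\zeta$. So $\cD'Y=YS$ away from $\zeta$. By (\ref{Yest2}) and $\beta\in L^4$,
\[
\frac1\epsilon\int_{r<\epsilon}|Y-Y_0|\,d^2k\leq C\big(\epsilon^{1/4}+\|\beta\|_{L^4(r<\epsilon)}\big)\to0,\qquad\epsilon\to0 .
\]
Cutting off test functions at distance $\epsilon$ from $\zeta$, we conclude that $\cD'(Y-Y_0)=YS$ across $\zeta$. Finally, $\cD'Y_0=\pi c\sigma\delta_\zeta$. \qed

\section{Proofs of Theorems \ref{main} and \ref{conv}}

\noindent{\bf Proof of Theorem \ref{main}.} The first statement is Lemma \ref{exist}. For the second, fix any $z$. The operator $I+T_z$ has closed range and index zero, so it is enough to show that its range is dense. We do this in three steps.

{\it Step 1: sources outside the disk.} Let $f\in C_0^\infty(|k|>A)$ be a row. For a.e.\ $\zeta$ apply Lemma \ref{prim} with
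\[
c=\pi^{-1}f(\zeta)E(z,\zeta)\sigma,\qquad \psi=c\,\Psi(\cdot,\zeta),
\]
where $\Psi$ is given by Lemma \ref{direct} for $V=Q$. Call the result $Y_\zeta$, and put
\[
W(k)=\int Y_\zeta(z,k)\,d^2\zeta,\qquad|k|>A .
\]
By Lemma \ref{direct}, $\alpha(\zeta)$ is a compactly supported $L^8$ function. So (\ref{Yest2}) and the H\"older inequality give
\[
e^{-\Re kz}\int|Y_\zeta(z,k)|\,d^2\zeta\leq C\big((1+|k|)^{-3/4}+\beta(k)\big)\in L^4(|k|>A).
\]
In particular, $Y_\zeta S$ is locally integrable for a.e.\ $\zeta$. Integrating statement 3) of Lemma \ref{prim} in $\zeta$, we get $\cD'W=WS+fE$ for $|k|>A$.

If $f$ is supported in $|k|>\rho>A$, then $W|_{K_\rho}\in\mathcal L_\rho\subset\cW_\rho$. Hence $W$ extends into $D$ so that $\cD'W=\cN W+fE$ in the whole plane. By (\ref{equiv}),
\begin{equation}\label{inv}
(I+T_z)(WE^{-1})=\cC'f .
\end{equation}

{\it Step 2: sources on the circle.} By Step 1, the range contains every $F\in C_0^\infty(\C)$ with $\cD'F=0$ near $\overline D$, since $F=\cC'\cD'F$. Such functions are dense in
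\[
\mathcal X=\{F\in L^4(\C):\ \cD'F=0\text{ in }D\}.
\]
Indeed, the part of $F$ in $D$ is approximated by $F(\tau k)$, $\tau\uparrow1$, cut off in a thin ring outside $\overline D$. The other part is approximated by functions in $C_0^\infty(|k|>A)$. So the range contains $\mathcal X$.

{\it Step 3: sources inside the disk.} Let $F\in C_0^\infty(\C)$ and $f=\cD'F$. By Lemma \ref{est}, for large $z'$ there is $w'\in L^4$ with $\cD'w'=w'S_{z'}+fE(z-z',\cdot)$. Then $w=1_Dw'E(z'-z,\cdot)$ satisfies $\cD'w=wS_z+f$ in $D$. This means that $(I+T_z)w-F\in\mathcal X$, so $F$ is in the range. The second statement is proved.

For a.e.\ $z$ the matrix $\Phi(z,\cdot)$ extends to a solution $W$ of (\ref{rh}), and $WE^{-1}-I\in L^4$ by Lemma \ref{direct}. Hence $W=v_zE$. Let $Q'$ be defined by (\ref{rec}). Lemma \ref{dress} gives $(Q-Q')\Phi=0$. Since $m(z,\cdot)-I\in L^4$, the matrix $\Phi(z,k)$ is invertible for a set of $k$ of positive measure. So $Q=Q'$, which is the third statement.

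Each element of the closure in the fourth statement solves $\cD'W=WS$ for $|k|>A$ and restricts to an element of $\mathcal L_\rho\subset\cW_\rho$. So it lies in $\cW$. Conversely, let $W$ solve (\ref{rh}), let $\rho>A$, and let a real $\chi\in C_0^\infty$ equal one near $\{|k|\leq\rho\}$. Then $\chi W=(I+T_0)^{-1}\cC'(W[\db\chi])$. Approximate $W[\db\chi]$ in $L^{4/3}$ by $f\in C_0^\infty(|k|>\rho)$ and use (\ref{inv}) with $z=0$. This gives $W|_{K_\rho}\in\mathcal L_\rho$, and $\rho$ is arbitrary. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{conv}.} The first sentence follows from Lemmas \ref{dress} and \ref{large}. The condition $Z=\emptyset$ is necessary by Theorem \ref{main}.

Assume that $Z=\emptyset$. Define $Q$ by (\ref{rec}), and put $\Phi=v_zE=Em$ for $|k|>A$. Note that $|m-I|=|w_z|$. By Lemmas \ref{dress} and \ref{large}, $Q\in L^2(\C)$ and $\Phi$ satisfies the hypotheses of Lemma \ref{prim}. It remains to show that $\cE\subset D$, for then $\Phi$ is the scattering solution of $Q$.

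Suppose that $\zeta\in\cE$ and $|\zeta|>A$. By the transposition used in Lemma \ref{direct}, there is a row $n\neq0$ with $n=-\cC'(nQ_\zeta)$. By Lemma \ref{est}, $n\in L^3\cap L^8$. Apply Lemma \ref{prim} with $c=0$, and fix $z$. The first term in (\ref{Yest}) satisfies
\[
p_r*|n|\leq C\min(r^{-1/3},r^{-3/4})\in L^4(\C_k).
\]
By the Minkowski inequality, the $L^4_k$ norm of the remaining term is at most
\[
\int\frac{|n(z')|\,\|m(z',\cdot)-I\|_4}{|z-z'|}\,d^2z' .
\]
This is finite, since the numerator lies in $L^{12/7}\cap L^{8/3}$. Thus $Y(z,\cdot)E^{-1}\in L^4(|k|>A)$. By statements 2) and 3) of the lemma, $Y(z,\cdot)$ extends to a solution of (\ref{rh}). Since $z\notin Z$, it vanishes. This holds for all $z$, so $\psi_1\Phi_{1\cdot}=\psi_2\Phi_{2\cdot}=0$. For a.e.\ $z$ neither row of $\Phi(z,\cdot)$ vanishes identically. Hence $n=0$, a contradiction, and $\cE\subset\overline D$.

Now pass to the data on $|k|<A_2$ described in Lemma \ref{triple}. Their triples extend to triples of the original data. A null vector for the new data therefore gives a trivial triple with $\Omega(A_2)=0$, and so it is zero. For the same reason the new data produce the same $\Phi$ for $|k|>A$, and hence the same $Q$. By what was just proved, $\cE\subset\{|k|\leq A_2\}\subset D$.

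Finally, by Theorem \ref{main} each potential has exactly one class of scattering data, and the class determines the potential by (\ref{rec}). \qed

\section{Scattering data from the D-t-N map}

Let $\gamma\in L^\infty(\cO)$, $\Re\gamma\geq c>0$ and $\gamma-1\in H_0^1(\cO)$. Extend $\gamma$ by one. The corresponding potential is in $L^2_{\rm comp}$, and $\log\gamma=-2\db^{-1}Q_{21}$. By Theorem \ref{main}, to reconstruct $\gamma$ we only need the data (\ref{lvdata}), for instance with $k_0=A$. They are obtained from the boundary integral equation used in \cite{nach} and \cite[section 6]{lv}. We check that it remains valid at our regularity.

Let $\mathcal G_k$ be the single layer operator on $\partial\cO$ whose kernel is
\[
g_k(z)=-\frac1{2\pi}\Big(\log|z|+\Re\int_0^z\frac{e^{k\xi}-1}\xi\,d\xi\Big).
\]
This function is real, $-\Delta g_k=\delta_0$, and $\partial g_k=-e^{kz}/(4\pi z)$. For $k\neq0$ put $U^0=(e^{kz}/k,\ e^{\overline{kz}}/\overline k)$.

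\begin{theorem}
A point $k\neq0$ is exceptional if and only if $I+\mathcal G_k(\Lambda_\gamma-\Lambda_1)$ has a kernel in $H^{1/2}(\partial\cO)$. For the other $k\neq0$, the equation $f+\mathcal G_k(\Lambda_\gamma-\Lambda_1)f=U^0$ has a unique row solution, and
\[
H(\eta,k)=\frac1{4\pi}\int_{\partial\cO}\begin{pmatrix}e^{-\eta z}\\e^{-\overline{\eta z}}\end{pmatrix}(\Lambda_\gamma-\Lambda_1)f\,dl .
\]
Hence (\ref{inteq}) and (\ref{rec}) reconstruct $\gamma$ from $\Lambda_\gamma$.
\end{theorem}
\pf Let $u$ solve (\ref{cond}) with trace $f$, and put $\varrho={\rm div}((\gamma-1)\nabla u)$. For $\varphi$ harmonic near $\overline\cO$,
\begin{equation}\label{ales}
\int_{\partial\cO}\varphi\,(\Lambda_\gamma-\Lambda_1)f\,dl=\int_\cO(\gamma-1)\nabla u\cdot\nabla\varphi=-\langle\varrho,\varphi\rangle .
\end{equation}
So the single layer potential of $(\Lambda_\gamma-\Lambda_1)f$ equals $-g_k*\varrho$ outside $\cO$.

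Let $e\in\C^2$ be a column. The boundary equation with right-hand side $U^0e$ says that $U=U^0e+g_k*\varrho$ has trace $f$. Since $\Delta U=\Delta u$ in $\cO$, this means that $U=u$ in $\cO$. Then $U\in H^1_{\rm loc}$ solves (\ref{cond}) in the plane, and
\begin{equation}\label{asym}
E^{-1}(\partial U,\db U)^t=e+O(1/|z|).
\end{equation}
Conversely, if a solution $U$ satisfies (\ref{asym}), then $U-U^0e-g_k*\varrho$ is constant by the Liouville theorem. So the solutions of the boundary equation correspond one-to-one to such $U$ modulo constants.

By the Meyers estimate for uniformly elliptic systems \cite[Chapter V]{gia}, $\nabla U\in L^s_{\rm loc}$ for some $s>2$. Testing (\ref{cond}) with $\varphi/\gamma$, $\varphi\in C_0^\infty$, gives $\Delta U=-\nabla\log\gamma\cdot\nabla U$. Thus $U\in W^{2,p}_{\rm loc}$ with $p>1$, and $\phi=\gamma^{1/2}(\partial U,\db U)^t$ solves (\ref{dirac}). By (\ref{asym}) and Lemma \ref{est}, $E^{-1}\phi-e\in L^4$. Conversely, for such a solution $\phi$ the forms
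\[
\gamma^{-1/2}(\phi_1dz+\phi_2d\overline z),\qquad \gamma^{1/2}(\phi_1dz-\phi_2d\overline z)
\]
are closed. The first defines $U$, and the closedness of the second is (\ref{cond}). Since $Q$ has compact support, (\ref{asym}) holds. Taking $e=0$, and then the two basis vectors, proves the statements on solvability.

Finally, let $U$ be the row that corresponds to $\Phi$. Then $\Phi-(\partial U,\db U)^t$ has compact support, so the first row of $\pi H(\eta,k)$ is
\[
\langle\db\Phi_{1\cdot},e^{-\eta z}\rangle=\tfrac14\langle\Delta U,e^{-\eta z}\rangle=-\tfrac14\langle\varrho,e^{-\eta z}\rangle .
\]
The second row is similar, and (\ref{ales}) gives the formula. \qed

\end{document}
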